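\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Local $C^{1,\beta}$-regularity of almost minimal partitions\\ of $\R^3$ into immiscible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the surface tensions, subject to the strict triangle inequality, for which Jean Taylor's theorem on soap films holds for immiscible fluids in $\R^3$. Almost minimal partitions are locally $C^{1,\beta}$ equivalent to cones if and only if every minimizing partition of the plane is a cone. The interfaces then meet in threes along curves, and the curves meet at isolated points modelled on simplicial convex polytopes. For three fluids the condition always holds, and such points never occur.
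\end{abstract}

\section{Introduction}

By the theorem of Jean Taylor \cite{Taylor}, a two dimensional almost minimal set in $\R^3$ is locally a $C^{1,\beta}$ image of a plane, of three half planes meeting at $120^\circ$, or of the cone over the edges of a regular tetrahedron. Guy David \cite{David} reproved this by a direct construction of competitors, and Yangqin Fang \cite{Fang} carried the construction to a sliding boundary. Recent work classifies the cones along a wire \cite{DG} and the entire minimizers \cite{CL}. In all these results every piece of film has the same surface tension.

For immiscible fluids, the interface between the fluids $i$ and $j$ has its own tension $\sigma_{ij}$. Minimizers exist under the triangle inequality \cite{AB,White96}. When that inequality is strict, a third fluid cannot infiltrate a nearly flat interface, so the interfaces are regular almost everywhere \cite{White86,Leonardi}. Planar clusters were described by Morgan \cite{Morgan}. In $\R^3$ we know of no description of the whole singular set for unequal tensions, even for three fluids. The closest statement is White's announcement \cite{White86} of regularity results for parts of the singular set; we know of no published proof of these and do not use them. The theorems of \cite{Simon,CES} near singular cones concern varifolds of multiplicity one, and those of \cite{Taylor73,DHMSS} concern chains modulo $p$.

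Two features of soap films are lost when the tensions differ. There is no fixed list of cones to be checked one by one, because the paired calibrations of Lawlor and Morgan \cite{LM} turn every convex polytope into a minimizing cone for suitable tensions. Also, a given triple junction need not be the singularity of least density, so a heavy triple curve might dissolve into lighter ones.

We follow the scheme of \cite{David,Fang}. One improves on the cone over a spherical section by straightening its arcs and moving its vertices, deduces that the density decays like a power, and turns the decay into a parameterization. In \cite{Fang} the vertices are handled by an explicit computation for each cone. We attach a polyhedral framework to the section, in the manner of Maxwell's reciprocal figures, and use Dehn's rigidity theorem \cite{Dehn} to treat all cones at once. The second difficulty is met by a comparison inequality for sections that are too \emph{short}, with a constant good enough to give a Liouville theorem for triple junctions. Inequalities in this direction were introduced by Rivi\`ere \cite{Riviere}; see also \cite{ESV}. The penalization in Section \ref{sec:cone} is borrowed from \cite{CiLe}, and the use of two centres in Theorem \ref{thm:liouville} from \cite{Simon}.

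We now give the definitions. Fix $N\ge2$ and numbers $\sigma_{ij}=\sigma_{ji}$, $1\le i,j\le N$, with $\sigma_{ii}=0$, $\sigma_{ij}>0$ for $i\ne j$, and
\[
\sigma_{ij}<\sigma_{il}+\sigma_{lj}\quad\text{whenever $i,j,l$ are distinct.}
\]
A \emph{partition} of an open set in $\R^n$, or of $\Sp$, is a map $\chi$ into $\{1,\dots,N\}$ whose level sets have locally finite perimeter. Its energy in a set $A$ is
\[
P(\chi,A)=\mu_\chi(A)=\sum_{i<j}\sigma_{ij}\,\HM^{n-1}\big(A\cap\partial^*\{\chi=i\}\cap\partial^*\{\chi=j\}\big),
\]
with $n=2$ on $\Sp$. The fluid $i$ is \emph{present} at $x$ if $\{\chi=i\}$ has positive measure in every neighbourhood of $x$. We write $\Gamma(\chi)$ for the set where at least two fluids are present, and $J(\chi)$ for the set of \emph{junction points}, where at least three are.

\begin{definition}
A partition $\chi$ of $U\subseteq\R^n$ is \emph{almost minimal}, with constants $\kappa\ge0$ and $\alpha\in(0,1]$, if
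\[
P(\chi,B_r(x))\le P(\chi',B_r(x))+\kappa r^{n-1+\alpha}
\]
whenever $\{\chi'\neq\chi\}\Subset B_r(x)\Subset U$. It is \emph{minimizing} if this holds with $\kappa=0$.
\end{definition}

Clusters that minimize the energy with prescribed volumes, with or without gravity, are locally almost minimal with $\alpha=1$; see \cite[Chapter 29]{Maggi}.

A partition is a \emph{cone} about $y$ if it is invariant under dilations centred at $y$; we take $y=0$ unless we say otherwise. A \emph{$\sigma$-polytope} is a convex polytope $Q\subseteq\R^n$ whose vertices are labelled by fluids, so that every edge with labels $i,j$ has length $\sigma_{ij}$. Its \emph{fan} is the cone that assigns to $x$ the label of the vertex $p$ for which $p\cdot x$ is largest. The fan in $\R^3$ of a triangle is called a \emph{wedge}. Its interfaces are three half planes meeting along a line at the equilibrium angles. Consider the following condition on the tensions.
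\begin{equation}\tag{P}\label{P}
\text{Every minimizing partition of $\R^2$ is a cone about some point.}
\end{equation}

\begin{theorem}\label{mainthm}
\emph{(1)} Assume \eqref{P}. There is $\beta=\beta(\sigma,\alpha)>0$ with the following property. Let $\chi$ be almost minimal in $U\subseteq\R^3$, and let $x\in U$. Then $\chi$ has a unique blow-up limit $C$ at $x$, and $C$ is the fan of a point, a segment, a triangle, or a simplicial three dimensional $\sigma$-polytope. Moreover there is a $C^{1,\beta}$ diffeomorphism $\Phi$ from a neighbourhood of $0$ onto a neighbourhood of $x$ such that
\[
\Phi(0)=x,\qquad D\Phi(0)=I,\qquad \chi\circ\Phi=C\ \text{ a.e.}
\]
\emph{(2)} If \eqref{P} fails, there is an almost minimal partition $\chi$ of a ball about $0$ in $\R^3$, with $\alpha=1/3$, such that $\chi\circ\Phi$ does not agree with a cone near $0$ for any local $C^1$ diffeomorphism $\Phi$ fixing $0$.
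\end{theorem}

\begin{theorem}\label{thm:three}
If $N=3$, then \eqref{P} holds for all tensions, and every minimizing cone in $\R^3$ is the fan of a point, a segment or a triangle. So the junction set of an almost minimal partition into three fluids is a one dimensional $C^{1,\beta}$ submanifold without boundary, along which three $C^{1,\beta}$ sheets meet at the equilibrium angles.
\end{theorem}

Condition \eqref{P} also holds if the largest tension is less than $\sqrt2$ times the least, and if the tensions are the distances between points in general position in a Euclidean space. It fails for an open set of tensions when $N=4$. These facts are proved in Section \ref{sec:three}. When \eqref{P} fails we do not describe the singular set beyond part (2).

\section{Monotonicity of the density}

In this section $n\in\{2,3\}$. The letters $K$ and $c$ stand for large and small positive constants that depend only on $\sigma$ and $\alpha$, unless we say otherwise. We write $\sigma_-$ and $\sigma_+$ for the least and the largest tension between distinct fluids, and $|A|$ for the volume of $A$, or its area if $A\subseteq\Sp$. Partitions converge if they converge locally in measure. The energy is lower semicontinuous \cite{AB}.

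Let $\chi$ be almost minimal. Gluing any $\chi'$ inside a ball to $\chi$ outside gives, for a.e.\ $r$,
\begin{equation}\label{eq:glue}
P(\chi,B_r(x))\le P(\chi',B_r(x))+\sigma_+\HM^{n-1}(\{\chi\ne\chi'\}\cap\partial B_r(x))+\kappa r^{n-1+\alpha}.
\end{equation}
Hence $P(\chi,B_r(x))\le Kr^{n-1}$ when $\kappa r^\alpha\le1$. As usual, it follows that almost minimal partitions $\chi_k$ with bounded constants $\kappa_k$ have a convergent subsequence. If $\kappa_k\to0$, the limit $\chi$ is minimizing and $\mu_{\chi_k}\to\mu_\chi$ weakly. We also use the standard fact that a partition $Y$ of $\R^2$ is minimizing if and only if the cylinder $Y(x_1,x_2)$ is minimizing in $\R^3$.

The next lemma is the elimination property of \cite{White86,Leonardi}. We include a proof that covers our class.

\begin{lemma}\label{le:elim}
There are $\eta,\eta'>0$ with the following property. Let $\chi$ be almost minimal in $B_r(x)$ with $\kappa r^\alpha\le\eta'$. If the fluids other than $i$ and $j$ occupy a volume at most $\eta r^n$ in $B_r(x)$, then none of them is present in $B_{r/4}(x)$. The case $i=j$ is allowed.
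\end{lemma}
\begin{proof}
Put $F=\{\chi\notin\{i,j\}\}$ and $V(y,s)=|F\cap B_s(y)|$. Suppose first that $\kappa=0$ and $i\ne j$. The numbers $\varphi(l)=(\sigma_{ij}+\sigma_{il}-\sigma_{jl})/2$ lie between $\varphi(i)=0$ and $\varphi(j)=\sigma_{ij}$. By the strict triangle inequality, $|\varphi(l)-\varphi(m)|<\sigma_{lm}$ for every pair $\{l,m\}\neq\{i,j\}$. In $B_s(x)$ replace $\chi$ by $i$ where $\varphi(\chi)<t$, and by $j$ elsewhere. Averaging \eqref{eq:glue} over $t\in(0,\sigma_{ij})$ gives
\[
c\,\HM^{n-1}(\partial^*F\cap B_s(x))\le \partial_sV(x,s)\quad\text{for a.e.\ }s.
\]
If $i=j$, we get the same inequality on replacing $\chi$ by $i$. The isoperimetric inequality yields $V^{(n-1)/n}\le K\partial_sV$. So $V(x,r/2)=0$ if $\eta<|B_1|$ is small enough.

Now let $\kappa r^\alpha\le\eta'$. By compactness and the first case, $V(x,r/2)\le\eta(r/4)^n$ if $\eta'$ is small. Then $V(y,r/4)\le\eta(r/4)^n$ for all $y\in B_{r/4}(x)$. Repeating the argument at $y$ shows that $y$ is not a density point of $F$.
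\end{proof}

Thus, if $\chi_k\to\chi$ with $\kappa_k$ bounded, and at most two fluids are present at $x$ in $\chi$, then for large $k$ no other fluid of $\chi_k$ is present in a fixed neighbourhood of $x$. In particular, limits of junction points are junction points.

Put $\Theta(x,r)=r^{1-n}P(\chi,B_r(x))$. Let $\nu$ be the unit normal to the interfaces, and define $\vartheta\in[0,\pi/2]$ by $\sin\vartheta(y)=|\nu(y)\cdot(y-x)|/|y-x|$. If $\chi$ is minimizing, $\mu_\chi$ is a stationary varifold, so that
\begin{equation}\label{eq:mono}
\Theta(x,s)-\Theta(x,r)=\int_{B_s(x)\setminus B_r(x)}\frac{\sin^2\vartheta}{|y-x|^{n-1}}\,d\mu_\chi(y).
\end{equation}
Consequently its blow-up and blow-down limits are minimizing cones.

Now let $n=3$. For a partition $Z$ of $\Sp$ we put $L(Z)=P(Z,\Sp)$ and
\[
G(Z)=\tfrac12L(Z)-\inf\big\{P(\chi',\overline{B}_1):\chi'(y)=Z(y/|y|)\text{ for }|y|>1\big\}\ \ge0 .
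\]
This is the energy that can be saved on the cone over $Z$. For fixed $x$, let $Z_r(\omega)=\chi(x+r\omega)$, and let $\tau$ be the image of the measure $(1-\cos\vartheta)\mu_\chi$ under $y\mapsto|y-x|$.

\begin{lemma}\label{le:mono}
Let $\chi$ be almost minimal in $\R^3$ near $x$, and write $\Theta=\Theta(x,r)$. Then
\begin{equation}\label{eq:dtheta}
d\Theta=(L(Z_r)-2\Theta)\frac{dr}r+\frac{d\tau}{r^2},\qquad L(Z_r)-2\Theta\ge 2G(Z_r)-2\kappa r^\alpha\ \text{ a.e.}
\end{equation}
For a.e.\ $r<s\le2r$ with $\kappa s^\alpha\le1$,
\begin{equation}\label{eq:drift}
|\{Z_r\ne Z_s\}|\le K\big(r^{-2}\tau([r,s])\big)^{1/2}.
\end{equation}
If $\chi$ is minimizing, then also
\begin{equation}\label{eq:double}
d\Theta\ge2(L(Z_r)-2\Theta)\frac{dr}{r}.
\end{equation}
\end{lemma}
\begin{proof}
By the coarea formula, the image of $\cos\vartheta\,\mu_\chi$ under $y\mapsto|y-x|$ is $rL(Z_r)\,dr$. This gives the identity in \eqref{eq:dtheta}. The inequality follows from the definition of $G$ and almost minimality. The radial variation of $\chi$ bounds the left side of \eqref{eq:drift} by $Kr^{-2}\int_{B_s(x)\setminus B_r(x)}\sin\vartheta\,d\mu_\chi$, and we use the Cauchy--Schwarz inequality and $\sin^2\vartheta\le2(1-\cos\vartheta)$. Finally, $1-\cos\vartheta\ge\frac12\sin^2\vartheta$, so \eqref{eq:mono} gives $r^{-2}d\tau\ge\frac12d\Theta$. With \eqref{eq:dtheta} this is \eqref{eq:double}.
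\end{proof}

By \eqref{eq:dtheta}, $\Theta(x,r)+2\kappa r^\alpha/\alpha$ is nondecreasing. So the density $\Theta(x)=\lim_{r\to0}\Theta(x,r)$ exists. It is upper semicontinuous, also along convergent sequences of partitions with $\kappa_k\to0$. The blow-up limits at $x$ are minimizing cones of density $\Theta(x)$.

\section{Minimizing partitions of the plane}

We use the classical theory for two fluids \cite{Tamanini}, \cite[Chapters 26 and 28]{Maggi}, in the following form. If $\chi$ is almost minimal in the plane, then $\Gamma(\chi)\setminus J(\chi)$ is an embedded $C^1$ curve. If $\chi_k\to\chi$ with $\kappa_k$ bounded, then near each point of this curve $\Gamma(\chi_k)$ is a single arc for large $k$, and these arcs converge in $C^1$. For minimizing partitions the arcs are straight. The facts in the next lemma are essentially those of \cite{Morgan}.

\begin{lemma}\label{le:plane}
\emph{(1)} A minimizing cone in $\R^2$ is the fan of a $\sigma$-polytope. Any two vertices $p,p'$ of the polytope, with labels $i,j$, satisfy
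\begin{equation}\label{eq:diag}
|p-p'|\le\sigma_{ij}.
\end{equation}
In particular the labels are distinct.

\emph{(2)} If $Y$ is minimizing in $\R^2$, then $J(Y)$ is finite and $\Gamma(Y)$ is a finite union of segments and half lines. The half lines correspond one to one to the rays of the blow-down limit, with the same directions and adjacent fluids. If $Y$ has at most one junction point, it is a cone about some point.
\end{lemma}
\begin{proof}
(1) The cone has finitely many rays. Their unit directions, weighted by the tensions, sum to zero by stationarity. Turned by $90^\circ$, these vectors are the sides of the required polygon. Let $p,p'$ be nonadjacent. The weighted directions of the rays on one side of the diagonal $pp'$ have a sum of length $|p-p'|$. Move the common endpoint of these rays a distance $t$ in the direction of that sum, keep their points on $\partial B_1$ fixed, and join the new endpoint to $0$ by a segment. The energy changes by $t(\sigma_{ij}-|p-p'|)+O(t^2)$.

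(2) Blow-up and blow-down limits are cones, which have no junction point except possibly $0$. So junction points accumulate neither at a point nor at infinity. The components of $\Gamma(Y)\setminus J(Y)$ are straight, and the bound $P(Y,B_r(x))\le Kr$ shows that there are finitely many. The statement on half lines follows from Lemma \ref{le:elim} and the convergence of arcs. If there is no junction point, $\Gamma(Y)$ consists of parallel lines, and hence of at most one. If there is one, the half lines issuing from it meet every line, so they make up $\Gamma(Y)$.
\end{proof}

Assume \eqref{P}, and let $\chi_k$ be almost minimal near $x\in\R^2$ with $\kappa_k$ bounded. Then
\begin{equation}\label{eq:sep}
\text{there are no distinct }y_k,y_k'\in J(\chi_k)\text{ with }y_k\to x\text{ and }y_k'\to x .
\end{equation}
Otherwise, rescaling by $|y_k-y_k'|$ would produce a minimizing partition of $\R^2$ with two junction points.

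\begin{lemma}\label{le:threerays}
If \eqref{P} holds, every minimizing cone in $\R^2$ has at most three rays.
\end{lemma}
\begin{proof}
Suppose that some polygon $p_1\cdots p_\ell$ with $\ell\ge4$ has a minimizing fan. Consider all polygons with the same labels and a minimizing fan. By \eqref{eq:diag} and the strict triangle inequality, their angles stay away from $\pi$, so they form a compact set modulo translations. Choose one, $Q$, for which $|p_1-p_3|$ is largest, and let $C$ be its fan. Moving only $p_2$ and $p_3$, we find strictly convex $\sigma$-polygons $Q_k\to Q$ in which this diagonal is longer. Their fans $C_k$ are not minimizing.

Let $\chi_k$ minimize $P(\cdot,\overline B_1)$ among the partitions equal to $C_k$ outside $B_1$. Then $P(\chi_k,\overline B_1)<P(C_k,\overline B_1)$. Any limit of the $\chi_k$ equals $C$ outside $B_1$ and has no more energy than $C$. It is therefore minimizing in $\R^2$, and by \eqref{P} it equals $C$.

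We claim that for large $k$ each interface of $\chi_k$ separates two fluids that are adjacent on $Q_k$. Away from $0$ this follows from Lemma \ref{le:elim}. The lemma remains valid at points of $\partial B_1$, because its proof only modifies the set $F$, which lies in $\overline B_1$. In a small disc about $0$ there is at most one junction point, by \eqref{eq:sep}. So every segment of $\Gamma(\chi_k)$ in that disc reaches its boundary, and the claim follows.

Let $\xi(y)$ be the vertex of $Q_k$ with label $\chi_k(y)$. By the claim, $\operatorname{div}\xi\le\mu_{\chi_k}$ as measures. For $C_k$ in place of $\chi_k$ there is equality. The total mass of $\operatorname{div}\xi$ on $\overline B_1$ depends only on the values outside $B_1$. Hence $P(\chi_k,\overline B_1)\ge P(C_k,\overline B_1)$, a contradiction.
\end{proof}

\section{Improving on the cone}\label{sec:cone}

We assume \eqref{P} from here to the end of Section \ref{sec:param}.

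\subsection{Reduction to nets of curves}

Put $\Lambda=4\sigma_+$. We call a partition $Z$ of $\Sp$ a \emph{net} if $L(Z)\le L(Z')+\Lambda|\{Z\ne Z'\}|$ for every partition $Z'$.

\begin{lemma}\label{le:select}
For every partition $Z$ of $\Sp$ there is a net $Z'$ with
\[
\Lambda|\{Z\ne Z'\}|\le L(Z)-L(Z')\le4\big(G(Z)-G(Z')\big).
\]
\end{lemma}
\begin{proof}
Let $Z'$ minimize $L(\cdot)+\Lambda|\{\,\cdot\ne Z\}|$. Then $Z'$ is a net and the first inequality holds. A filling of $Z'$ becomes a filling of $Z$ at an extra cost, on the unit sphere, of at most $\sigma_+|\{Z\ne Z'\}|\le\frac14(L(Z)-L(Z'))$. This gives the second inequality.
\end{proof}

\begin{lemma}\label{le:nets}
If $Z$ is a net, $\Gamma(Z)$ is a finite embedded graph whose edges are arcs or closed curves of geodesic curvature at most $\Lambda/\sigma_-$. Its vertices are the junction points, and three edges leave each of them in distinct directions. Every sequence of nets has a subsequence $Z_k$ converging to a net $Z_\infty$. For large $k$ the graphs $\Gamma(Z_k)$ and $\Gamma(Z_\infty)$ are isomorphic, and the edges converge in $C^1$ up to their endpoints.
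\end{lemma}
\begin{proof}
In stereographic charts, nets are almost minimal with $\alpha=1$ and a uniform $\kappa$. The first variation gives the curvature bound on $\Gamma\setminus J$, and \eqref{eq:sep} shows that junction points are a definite distance apart. So each component of $\Gamma\setminus J$ has length at least $c$, and is either closed or has both ends in $J$. As $L(Z)\le4\pi\Lambda$, there are finitely many. A blow-up limit at a junction point has three rays, by Lemma \ref{le:threerays}. Near each ray there is exactly one arc, so exactly three edges leave the point, tangent to these rays.

A limit $Z_\infty$ of nets is a net, by lower semicontinuity. Away from $J(Z_\infty)$ the arcs converge. Let $D$ be a small disc about a point of $J(Z_\infty)$. For large $k$ exactly three arcs of $\Gamma(Z_k)$ cross $\partial D$, and $D$ contains at most one junction point and no loop. So $D$ contains exactly one junction point, which is joined to the three crossing points, and nothing else. The curvature bound gives convergence in $C^1$.
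\end{proof}

\subsection{Deforming a net}

Let $Z$ be a net and $\Gamma=\Gamma(Z)$. Orient each edge $e$, let $\sigma_e$ be its tension, and parameterize it by arc length as $f(s)$. The unit vector $\nn=f\times f'$ points from one component $F_e^-$ of $\Sp\setminus\Gamma$ into another, $F_e^+$. We call these components \emph{faces}. Norms and inner products of functions on $\Gamma$ are taken in $L^2(\sigma_e\,ds)$.

Project $\nn$ orthogonally onto the space of derivatives of maps $A\colon\Gamma\to\R^3$ that are continuous on $\Gamma$ and $H^1$ on each edge. This gives
\[
\nn=A'+\bar\nn,\qquad\text{and we put}\quad\delta(Z)=\|A'\|.
\]
Being orthogonal to all such derivatives, $\bar\nn$ is a constant $\bar\nn_e$ on each edge, and $\sum_e\sigma_e\bar\nn_e[e]$ is a cycle. Every cycle on $\Sp$ bounds. So there are points $p(F)\in\R^3$, one for each face, such that
\begin{equation}\label{eq:frame}
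\sigma_e\bar\nn_e=p(F_e^+)-p(F_e^-).
\end{equation}

In the rest of this section $Z_k\to Z_\infty$ is a convergent sequence of nets, $\delta_k=\delta(Z_k)$, and constants may depend on $Z_\infty$.

\begin{lemma}\label{le:gain}
$G(Z_k)\ge c\,\delta_k^2$ for large $k$.
\end{lemma}
\begin{proof}
We have $\|\bar\nn\|\le\|\nn\|$ and the edges have length at least $c$, so $|A'|\le K$. Let $A$ vanish at one point of each component of $\Gamma$; then $|A|\le K\delta_k\le K$. By Lemma \ref{le:nets}, nearby points of $\Gamma$ are joined in $\Gamma$ by paths of length comparable to their distance. So $X=A\times f$ is $K$-Lipschitz on $\Gamma$, and we extend it to a $K$-Lipschitz map $\Sp\to\R^3$.

Fix $\psi\in C^1_c(1/2,1)$ with $\int\psi=1$, and put $W(y)=\psi(|y|)X(y/|y|)$. For $0<t\le c$ the map $\id-tW$ is a bi-Lipschitz homeomorphism, equal to the identity outside $B_1$. So it carries the cone over $Z_k$ to a filling of $Z_k$. Its Jacobian on the cone over $\Gamma$ is at most $1-t\operatorname{div}^{\top}W+\frac12t^2|\nabla^{\top}W|^2$. Since $X\cdot f=0$ and $X'\cdot f'=A'\cdot\nn$, the weighted integral of $\operatorname{div}^\top W$ over that cone is $\langle A',\nn\rangle=\delta_k^2$. The weighted integral of $|\nabla^\top W|^2$ is at most $K\delta_k^2$. Hence $G(Z_k)\ge(t-Kt^2)\delta_k^2$.
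\end{proof}

\begin{lemma}\label{le:fan}
A net with $\delta(Z)=0$ is the trace on $\Sp$ of the fan of a point, a segment, a triangle, or a simplicial three dimensional $\sigma$-polytope.
\end{lemma}
\begin{proof}
Here $\nn=\bar\nn_e$ on $e$, so $e$ lies on the great circle orthogonal to $\bar\nn_e$. Put $h(y)=p(F)\cdot y$ on the cone over $F$. By \eqref{eq:frame}, $h$ is continuous, and its gradient jumps by $\sigma_e\nn$ when we cross an edge in the direction $\nn$. So $h$ is convex. It is the support function of the convex hull $Q$ of the points $p(F)$, and it fails to be differentiable exactly on the cone over $\Gamma$. Thus $Z$ is the trace of the fan of $Q$. The two dimensional faces of $Q$ correspond to junction points, so they are triangles.
\end{proof}

\subsection{The length of a nearly straight net}

Suppose now that $\delta_k\to0$ and that $Z_\infty$ is not constant. Then $\delta(Z_\infty)=0$, so $Z_\infty$ comes from a polytope $Q$ as in Lemma \ref{le:fan}. We identify the edges and faces of $Z_k$ with those of $Z_\infty$, and write $\nn^0_e$ for the constant value of $\nn$ on the edge $e$ of $Z_\infty$. On the edge $e$ of $Z_k$ we put $z=f\cdot\nn_e^0$, and we set $\mathcal Q(z)=\|z'\|^2-\|z\|^2$.

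\begin{lemma}\label{le:length}
After we rotate the $Z_k$ by rotations that tend to the identity,
\begin{equation}\label{eq:close}
\|\nn-\nn^0\|+\|z'\|+\sup|z|\le K\delta_k,
\end{equation}
each junction point of $Z_k$ is within $K\delta_k$ of the corresponding one of $Z_\infty$, and
\begin{equation}\label{eq:expand}
L(Z_k)-L(Z_\infty)=\tfrac12\mathcal Q(z)+o(\delta_k^2).
\end{equation}
\end{lemma}
\begin{proof}
Since $|\nn|=1$, we have $\big||\bar\nn_e|-1\big|\le K\delta_k$. By \eqref{eq:frame}, the points $p(F)$ of $Z_k$ form a framework whose edge lengths differ from those of $Q$ by at most $K\delta_k$. Up to translation this framework converges to $Q$.

Dehn's theorem \cite{Dehn} says that a simplicial convex polytope in $\R^3$ is infinitesimally rigid: a motion of the vertices that preserves all edge lengths to first order is an infinitesimal rigid motion. By the inverse function theorem, applied on a slice transverse to the rigid motions, our framework is within $K\delta_k$ of a congruent copy of $Q$. For a segment or a triangle the same is clear. After a rotation we therefore have $|\bar\nn_e-\nn_e^0|\le K\delta_k$, which bounds $\|\nn-\nn^0\|$. As $z=f\cdot(\nn^0-\nn)$ and $z'=f'\cdot(\nn^0-\nn)$, we get \eqref{eq:close}. At a junction point $y^0$ of $Z_\infty$ the three vectors $\nn_e^0$ span $(y^0)^\perp$. So the corresponding junction point $y$ of $Z_k$ satisfies $|y-y^0|\le K\delta_k$.

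Let $\phi$ be the angle along the great circle orthogonal to $\nn^0_e$. Then $1=(1-z^2)\phi'^2+z'^2/(1-z^2)$, and $z,z'\to0$ uniformly. Hence
\begin{equation}\label{eq:phi}
\phi'=1+\tfrac12(z^2-z'^2)+o(z^2+z'^2).
\end{equation}
Let $t_e$ be the unit tangent that points into the edge $e$ of $Z_\infty$ at an endpoint $y^0$. The angles of $y$ and $y^0$ differ by $\arctan(t_e\cdot y/y^0\cdot y)=t_e\cdot y+O(\delta_k^3)$. Since $\sum\sigma_et_e=0$ at $y^0$, it follows that $\sum_e\sigma_e\int_e\phi'\,ds=L(Z_\infty)+O(\delta_k^3)$. Integrating \eqref{eq:phi} gives \eqref{eq:expand}.
\end{proof}

\begin{lemma}\label{le:wedge}
If $Q$ is a triangle, then $G(Z_k)\ge\frac12\big(L(Z_\infty)-L(Z_k)\big)-o(\delta_k^2)$.
\end{lemma}
\begin{proof}
Let the junction points of $Z_\infty$ be $\pm e_3$, and orient the edges from north to south. The vectors $\nn_e^0$ are horizontal. We rescale the parameter on each edge of $Z_k$ to $[0,\pi]$, which changes the quadratic expressions below by $O(\delta_k^3)$. Then $z$ belongs to the space $\mathcal V$ of triples in $H^1(0,\pi)$ such that $z_e(0)=a\cdot\nn_e^0$ and $z_e(\pi)=b\cdot\nn^0_e$ for some $a,b\in\R^2$.

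On the subspace $\{b=-a\}$, which has codimension two, we have $\mathcal Q\ge0$. Indeed, its elements are $(a\cdot\nn_e^0)\cos s+u_e$ with $u_e\in H^1_0(0,\pi)$. The first term does not contribute to $\mathcal Q$, and $\mathcal Q(u)\ge0$ by Wirtinger's inequality.

For $w\in\R^2$ let $z^w$ be the constant triple $(w\cdot\nn_e^0)_e$. These triples form a plane in $\mathcal V$, and $\mathcal Q(z^w,u)=-\langle z^w,u\rangle$ for all $u$. Write $z=z^w+u$ with $u$ orthogonal to this plane; then $|w|\le K\delta_k$. We must have $\mathcal Q(u)\ge0$, for otherwise $\mathcal Q$ would be negative definite on a three dimensional space. By \eqref{eq:expand},
\begin{equation}\label{eq:short}
L(Z_\infty)-L(Z_k)\le\tfrac12\|z^w\|^2+o(\delta_k^2).
\end{equation}

We fill $Z_k$ by the cone with apex $w$. Its energy is $\frac12\sum\sigma_e\int|(f-w)\times f'|\,ds$, and
\[
|(f-w)\times f'|=\big((1-w\cdot f)^2+(w\cdot\nn)^2\big)^{1/2}=1-w\cdot f+\tfrac12(w\cdot\nn)^2+O(\delta_k^3).
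\]
Measure $\phi$ from $e_3$, and let $t_e$ be the tangent of $Z_\infty$ at $e_3$. Then
\[
w\cdot f=(1-z^2)^{1/2}(w\cdot t_e)\sin\phi+z\,(w\cdot\nn_e^0).
\]
By \eqref{eq:phi}, $\int_e(1-z^2)^{1/2}\sin\phi\,ds=2+O(\delta_k^2)$. Also $\sum\sigma_et_e=0$. So $\sum\sigma_e\int w\cdot f=\|z^w\|^2+O(\delta_k^3)$. By \eqref{eq:close}, $\|w\cdot\nn\|^2=\|z^w\|^2+O(\delta_k^3)$. Therefore $G(Z_k)\ge\frac14\|z^w\|^2-O(\delta_k^3)$, and we conclude with \eqref{eq:short}.
\end{proof}

\subsection{The comparison theorem}

We use the same letter for a cone and its trace on $\Sp$. Let $\mathcal D$ be the set of densities of minimizing cones in $\R^3$.

\begin{theorem}\label{thm:epi}
\emph{(1)} Every minimizing cone in $\R^3$ is a fan as in Lemma \ref{le:fan}. Up to rotation there are finitely many, so $\mathcal D$ is finite.

\emph{(2)} There are $\varepsilon,c>0$ such that, if $\theta\in\mathcal D\setminus\{0\}$ and $|L(Z)-2\theta|\le\varepsilon$, then
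\[
G(Z)\ge c\,|L(Z)-2\theta|.
\]
\emph{(3)} We can choose $\varepsilon$ so that, if $Y$ is a minimizing wedge of density $\theta$, $|\{Z\ne Y\}|\le\varepsilon$ and $0\le2\theta-L(Z)\le\varepsilon$, then
\[
G(Z)\ge\tfrac14\big(2\theta-L(Z)\big).
\]
\end{theorem}
\begin{proof}
(1) The trace of a minimizing cone has $G=0$. It is a net by Lemma \ref{le:select}, and has $\delta=0$ by Lemma \ref{le:gain}. So Lemma \ref{le:fan} applies. If such traces $Z_k$ converge, then \eqref{eq:close} with $\delta_k=0$ shows that for large $k$ they are rotations of the limit. The set of minimizing cones is compact, so it consists of finitely many orbits.

(2) Suppose that $L(Z_k)\to2\theta$, $L(Z_k)\neq2\theta$ and $G(Z_k)=o(|L(Z_k)-2\theta|)$. By Lemma \ref{le:select} the nets $Z_k'$ have the same properties for large $k$. So we may assume that the $Z_k$ are nets and converge, with $L(Z_\infty)=2\theta$. By Lemma \ref{le:gain}, $\delta_k\to0$. By Lemma \ref{le:length}, $|L(Z_k)-2\theta|\le K\delta_k^2\le KG(Z_k)$, a contradiction.

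(3) By (1) we may fix $Y$. Suppose that $Z_k\to Y$, $L(Z_k)\to2\theta$ and $G(Z_k)<\frac14(2\theta-L(Z_k))$. Again Lemma \ref{le:select} lets us assume that the $Z_k$ are nets. Lemmas \ref{le:gain} and \ref{le:wedge} give $(1+o(1))G(Z_k)\ge\frac12(2\theta-L(Z_k))$, a contradiction.
\end{proof}

By (1), a minimizing cone that is close enough to another one is a rotation of it.

\section{Approximation by cones}

Fix $\varepsilon_0\le\min\{1,\varepsilon/4\}$, positive and smaller than the distance between any two elements of $\mathcal D$.

\begin{lemma}\label{le:decay}
There is $\gamma\in(0,\alpha/4]$ with the following property. Let $\chi$ be almost minimal in $B_{r_2}(x)\subseteq\R^3$, where $0\le r_1<r_2\le\infty$, and let $\theta\in\mathcal D\setminus\{0\}$. Suppose that
\[
|\Theta(x,r)-\theta|+\kappa r^\alpha\le\eta\le\varepsilon_0\qquad\text{for }r_1<r<r_2 .
\]
Then, for a.e.\ $r<s$ in $(r_1,r_2)$,
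\[
|\{Z_r\ne Z_s\}|\le K\eta^{1/2}\big((r_1/r)^\gamma+(s/r_2)^\gamma\big).
\]
\end{lemma}
\begin{proof}
Write $L=L(Z_r)$. We claim that $L-2\Theta\ge2\gamma|\Theta-\theta|-K\kappa r^\alpha$ for a.e.\ $r$, if $\gamma$ is small. This is clear if $L-2\Theta\ge|\Theta-\theta|$. Otherwise $-2\kappa r^\alpha\le L-2\Theta<|\Theta-\theta|$, and so
\[
|\Theta-\theta|-2\kappa r^\alpha\le|L-2\theta|\le4\varepsilon_0 .
\]
The claim then follows from \eqref{eq:dtheta} and Theorem \ref{thm:epi}(2).

Put $E(r)=\Theta(x,r)-\theta+M\kappa r^\alpha$. If $M=M(\sigma,\alpha)$ is large, the claim and \eqref{eq:dtheta} give
\[
dE\ge2\gamma|E|\,\frac{dr}r+\frac{d\tau}{r^2}.
\]
Thus $E$ is nondecreasing, $r^{-2\gamma}E$ is nondecreasing where $E\ge0$, and $r^{2\gamma}|E|$ is nonincreasing where $E\le0$. Hence $|E(t)|\le K\eta((r_1/t)^{2\gamma}+(t/r_2)^{2\gamma})$. By \eqref{eq:drift}, $|\{Z_t\ne Z_{t'}\}|\le K(E(t')-E(t))^{1/2}$ for a.e.\ $t<t'\le2t$. Summing along a geometric sequence of radii gives the lemma.
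\end{proof}

With $r_1=0$ and $\theta=\Theta(x)$, we find that $\chi$ has a unique blow-up limit $C_x$ at $x$, and
\begin{equation}\label{eq:rate}
r^{-3}\,|\{\chi\ne C_x(\cdot-x)\}\cap B_r(x)|\le K\eta^{1/2}(r/r_2)^\gamma\qquad\text{for }r\le r_2 .
\end{equation}
(If $\Theta(x)=0$, then $\chi$ is constant near $x$ by Lemma \ref{le:elim}.) With $r_2=\infty$, we find that a minimizing partition of $\R^3$ has a unique blow-down limit, which does not depend on the centre.

In the next two statements $\chi$ is minimizing in $\R^3$, its blow-down limit is a wedge $Y$ of density $\theta$, and $e(x,r)=\theta-\Theta(x,r)$. This is nonnegative and nonincreasing in $r$.

\begin{lemma}\label{le:fast}
There is $\varepsilon_1\in(0,\varepsilon_0]$, depending only on $\sigma$, such that $e(x,s)\le\varepsilon_1$ implies $e(x,r)\le(s/r)^{4/3}$ for all $r\ge s$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:decay}, $|\{Z_r\ne Y\}|\le K\varepsilon_1^{1/2}\le\varepsilon$ for a.e.\ $r>s$. Write $L=L(Z_r)$ and $e=e(x,r)$. If $L\ge2\theta$, then $L-2\Theta\ge2e$. If $L<2\theta$, then $2\theta-L\le2e\le\varepsilon$, because $L\ge2\Theta$. Theorem \ref{thm:epi}(3) gives $\Theta\le\frac12L-\frac14(2\theta-L)$, that is, $2\theta-L\le\frac43e$. In both cases $L-2\Theta\ge\frac23e$. By \eqref{eq:double}, $-de\ge\frac43e\,dr/r$.
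\end{proof}

What matters in this lemma is that the exponent is larger than $1$.

\begin{theorem}\label{thm:liouville}
A minimizing partition of $\R^3$ whose blow-down limit is a wedge is a translate of that wedge.
\end{theorem}
\begin{proof}
Call $(x,r)$ \emph{pinched} if $e(x,r)\le\varepsilon_1$, and put $s(x)=\inf\{r:(x,r)\text{ is pinched}\}<\infty$. If $s(x)=0$ for some $x$, then $\Theta(x)=\theta$ by the choice of $\varepsilon_0$. In that case $\chi$ is a cone about $x$ by \eqref{eq:mono}, and we are done. So suppose that $s>0$ everywhere. Then $s$ is bounded below on compact sets, since $x_k\to x$ and $s(x_k)\to0$ imply $s(x)=0$.

\emph{Step 1.} There is $A=A(\sigma)>1$ with the following property. If $(x,r)$ is pinched, $|\xi|=1$ and
\begin{equation}\label{eq:tilt}
\int_{B_{Ar}(x)}(\nu\cdot\xi)^2\,d\mu_\chi\le\frac{r^2}{A},
\end{equation}
then there is a pinched pair $(x',r/2)$ with $|x'-x|\le Ar$ and $x'\cdot\xi=x\cdot\xi$.

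Otherwise take counterexamples with $A\to\infty$, normalized so that $x=0$, $r=1$ and $\xi=e_3$. A subsequence converges to a minimizing partition that is invariant in the direction $e_3$. Its density at infinity lies in $\mathcal D\cap[\theta-\varepsilon_1,\theta]=\{\theta\}$. By \eqref{P} it is a cone about some point $x'\in e_3^\perp$. So $(x',1/2)$ is pinched far along the sequence, a contradiction.

\emph{Step 2.} Let $T$ be large. There is a point $y$ such that $s\ge s(y)/2$ on $\overline B_{Ts(y)}(y)$. Otherwise we could halve $s$ again and again, with summable displacements, and reach a point where $s=0$. We translate and rescale so that $y=0$ and $s(0)=1$. By Lemma \ref{le:decay}, $|\{Z_r\ne Y\}|\le Kr^{-\gamma}$ for a.e.\ $r>1$. So $\chi(T\,\cdot)\to Y$ as $T\to\infty$, although the normalization depends on $T$.

Let $\mathcal A=\overline B_T\setminus B_{T/4}$ and $\rho=\inf_{\mathcal A}s$. Then $\rho\ge1/2$. Also $\rho/T\to0$, because $Y$ has density $\theta$ along its axis. Choose $y'\in\mathcal A$ with $s(y')<2\rho$. By Lemma \ref{le:fast},
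\begin{equation}\label{eq:two}
e(0,r)+e(y',r)\le K(\rho/r)^{4/3}\qquad\text{for }r\ge4\rho .
\end{equation}
Hence $Y$ has density $\theta$ at every limit point of $y'/T$. So the unit vector $\xi=y'/|y'|$ approaches the axis of $Y$.

\emph{Step 3.} The ball $D=B_{T/4}(-T\xi/2)$ lies in $\mathcal A$, at distance at least $T/4$ from $0$ and from $y'$. We apply \eqref{eq:mono} at these two points. Since $\nu\cdot y'=\nu\cdot x-\nu\cdot(x-y')$, estimate \eqref{eq:two} gives
\begin{equation}\label{eq:upper}
\int_D(\nu\cdot\xi)^2\,d\mu_\chi\le KT^2(\rho/T)^{4/3}.
\end{equation}

For large $T$ the pairs $(-t\xi,T/(100A))$ with $t\in[0.4T,0.6T]$ are all pinched. Starting from each of them, we apply Step 1 as long as \eqref{eq:tilt} holds. The centres stay in the plane $\{x\cdot\xi=-t\}$, and the balls $B_{Ar}(x)$ stay in $D$. Pinched pairs centred in $\mathcal A$ have radius at least $\rho$. So the process stops at a pair $(x_t,r_t)$ with $r_t\ge\rho$ for which \eqref{eq:tilt} fails.

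By Vitali's lemma, we can select disjoint intervals $(t-Ar_t,t+Ar_t)$ with $\sum r_t\ge cT$. The corresponding balls are disjoint, so
\[
\int_D(\nu\cdot\xi)^2\,d\mu_\chi\ge\sum\frac{r_t^2}{A}\ge c\,\rho T .
\]
With \eqref{eq:upper} this gives $T/\rho\le K$, which contradicts $\rho/T\to0$.
\end{proof}

\section{Parameterization of almost minimal partitions}\label{sec:param}

The \emph{spine} $V$ of a minimizing cone $C$ is the space of translations that preserve it. If $C$ has density $\theta$, its density ratios are at most $\theta$, and $V$ is the set of points where its density equals $\theta$.

\begin{lemma}\label{le:noholes}
Let $C$ be a minimizing cone of density $\theta$ with $\dim V\in\{1,2\}$. Let $\chi_k\to C$ be almost minimal in $B_1$, with $\kappa_k\to0$. Then every $y\in V\cap B_1$ is a limit of points $y_k$ at which $\chi_k$ has density $\theta$.
\end{lemma}
\begin{proof}
Let $\dim V=2$. Near $y$ only the two fluids of $C$ are present in $\chi_k$, and there are points $y_k\in\Gamma(\chi_k)$ tending to $y$. The blow-up limit at $y_k$ contains only these two fluids, and it is not constant, by Lemma \ref{le:elim}. By Theorem \ref{thm:epi}(1) it is a rotation of $C$.

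Let $C$ be a wedge, and let $D$ be a small closed disc centred at $y$ and orthogonal to $V$. We claim that $D$ meets $J(\chi_k)$ for large $k$. The closed sets where the various fluids are present cover $D$. If no three of them meet, a partition of unity subordinate to slightly larger open sets maps $D$ to the complete graph on $\{1,\dots,N\}$. By Lemma \ref{le:elim}, the image of $\partial D$ is homotopic in this graph to the triangle formed by the three fluids of $C$. This is impossible. So there are $y_k\in J(\chi_k)$ with $y_k\to y$.

By upper semicontinuity and the finiteness of $\mathcal D$, the density at $y_k$ is at most $\theta$ for large $k$. Suppose that it is smaller along a subsequence, and hence less than $\theta-\varepsilon_0$. Fix a small $\eta<\varepsilon_0/2$ and a radius $R<1-|y|$, and put
\[
r_k=\sup\{r<R:\Theta_{\chi_k}(y_k,r)\le\theta-\eta\}.
\]
Then $r_k>0$ and $r_k\to0$. A subsequence of $\chi_k(y_k+r_k\,\cdot)$ converges to a minimizing partition $\chi$ of $\R^3$, with $0\in J(\chi)$ and $\Theta_\chi(0,1/2)\le\theta-\eta$. Lemma \ref{le:decay}, applied to $\chi_k$ on $(r_k,R)$, shows that the blow-down limit of $\chi$ is within $K\eta^{1/2}$ of $C$. For small $\eta$ it is therefore a rotation of $C$. By Theorem \ref{thm:liouville}, $\chi$ is a translated wedge. Its axis contains the junction point $0$, so $\Theta_\chi(0,1/2)=\theta$. This is a contradiction.
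\end{proof}

\begin{proposition}\label{pr:reg}
There are $\varepsilon_2,\beta>0$ with the following property. Let $C$ be a minimizing cone in $\R^3$, with density $\theta$ and spine $V$. Let $\chi$ be almost minimal in $B_1$, with
\[
|\{\chi\ne C\}\cap B_1|+\kappa\le\eta\le\varepsilon_2 .
\]
If $V=\{0\}$, suppose also that $\Theta(0)=\theta$. Then there is a map $\Psi\colon B_{1/100}\to\R^3$ such that
\[
\|\Psi-\id\|_{C^{1,\beta}}\le K\eta^\beta,\qquad\chi=C\circ\Psi\ \text{ a.e.}
\]
If $C$ is the blow-up limit of $\chi$ at $0$, then $\Psi(0)=0$ and $D\Psi(0)=I$.
\end{proposition}
\begin{proof}
There are finitely many cones up to rotation, so we may fix $C$. We argue by downward induction on $\dim V$. If $C$ is constant, Lemma \ref{le:elim} lets us take $\Psi=\id$. Let $\dim V\le2$, and let $\pi$ be the orthogonal projection onto $V^\perp$.

\emph{Step 1: away from the spine.} Near a point $z\notin V$, the cone $C$ agrees with a translated minimizing cone that has a larger spine and convex level sets. We cover the unit sphere of $V^\perp$ by finitely many small balls and use the induction hypothesis. This gives $c_0,\beta_0>0$ with the following property. If $|\pi z|=1$, the level sets of $C$ in $B_{2c_0}(z)$ are convex. If moreover $\chi$ is almost minimal in $B_{1/2}(z)$, and $|\{\chi\ne C\}\cap B_{1/2}(z)|+\kappa\le\eta$ with $\eta$ small, then $\chi=C\circ\tilde\Psi$ on $B_{c_0}(z)$, where $\|\tilde\Psi-\id\|_{C^{1,\beta_0}}\le K\eta^{\beta_0}$.

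\emph{Step 2: along the spine.} Put $\Sigma=\{0\}$ if $V=\{0\}$, and $\Sigma=\{y\in\overline B_{1/4}:\Theta(y)=\theta\}$ otherwise. By \eqref{eq:glue} with $\chi'=C$, and by monotonicity, $\Theta(y,r)\le\theta+K\eta$ for $y\in\overline B_{1/4}$ and $r\le1/4$. So no density in $\overline B_{1/4}$ exceeds $\theta$, and $\Sigma$ is closed. For $y\in\Sigma$, \eqref{eq:rate} gives
\begin{equation}\label{eq:rate2}
r^{-3}\,|\{\chi\ne C_y(\cdot-y)\}\cap B_r(y)|\le K\eta^{1/2}r^\gamma\qquad\text{for }r\le1/4 .
\end{equation}
When $\varepsilon_2$ is small, $y$ is close to $V$ by upper semicontinuity. Hence $C_y$ is close to $C$, and $C_y=C\circ O_y^{-1}$ for a rotation $O_y$ close to $I$. Define the affine map
\[
T_y(x)=(I-\pi)x+\pi O_y^{-1}(x-y),\qquad\text{so that}\quad C\circ T_y=C_y(\cdot-y).
\]
For a rotation $O$ close to $I$ and $|w|\le1$ we have
\begin{equation}\label{eq:rigid}
|\{x\in B_2:C(O^{-1}(x-w))\ne C(x)\}|\ge c\,\big(|\pi(O^{-1}-I)|+|\pi w|\big).
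\end{equation}
For $w$ near $V$ this holds because the left side controls the displacement of the plane of each face of $C$, and the normals of the faces span $V^\perp$. For the other $w$ it holds by compactness. From \eqref{eq:rate2} and \eqref{eq:rigid}, used at the scales $1$ and $|y-y'|$, we get for $y,y'\in\Sigma$
\begin{equation}\label{eq:jets}
\|T_y-\id\|_{C^1(B_1)}\le K\eta^{1/2},\qquad
|DT_y-DT_{y'}|+\frac{|T_y(y')-T_{y'}(y')|}{|y-y'|}\le K\eta^{1/2}|y-y'|^\gamma .
\end{equation}

Let $x\in B_{1/100}\setminus\Sigma$, let $y$ be a nearest point of $\Sigma$, and put $d=|x-y|$. We claim that
\begin{equation}\label{eq:far}
d\le1/50\qquad\text{and}\qquad\dist(x,y+O_yV)\ge d/2 .
\end{equation}
This is clear if $V=\{0\}$. Otherwise the first inequality follows from Lemma \ref{le:noholes}. By \eqref{eq:rate2} the same lemma applies to $\chi(y+4dO_y\,\cdot)$. It shows that every point of $(y+O_yV)\cap B_{2d}(y)$ is within $d/4$ of $\Sigma$. This gives the second inequality.

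\emph{Step 3: patching.} Take a Whitney cover of $B_{1/100}\setminus\Sigma$ by balls $B_a$ with centres $x_a$ and radii $c_0d_a/4$, where $d_a=\dist(x_a,\Sigma)=|x_a-y_a|$ and $y_a\in\Sigma$. Let $\varphi_a$ be an associated partition of unity. By \eqref{eq:rate2} and \eqref{eq:far}, Step 1 applies to $\chi$ and $C_{y_a}(\cdot-y_a)$ around $x_a$, after rescaling, with $K\eta^{1/2}d_a^\gamma$ in place of $\eta$. Composing the resulting map with $T_{y_a}$, we obtain $\Psi_a$ such that $\chi=C\circ\Psi_a$ on $B_a$ and, with $\beta=\gamma\beta_0$,
\begin{equation}\label{eq:local}
d_a^{-1}|\Psi_a-T_{y_a}|+|D\Psi_a-DT_{y_a}|+d_a^{\beta_0}[D\Psi_a]_{\beta_0}\le K\eta^\beta d_a^\beta\quad\text{on }B_a .
\end{equation}
Put $\Psi=\sum\varphi_a\Psi_a$ off $\Sigma$, and $\Psi(y)=T_y(y)$ on $\Sigma$. By \eqref{eq:jets}, the estimate \eqref{eq:local} also holds for $\Psi$ in place of $\Psi_a$. As in the proof of Whitney's extension theorem, \eqref{eq:jets} and \eqref{eq:local} then show that $\Psi$ is of class $C^{1,\beta}$, that $D\Psi=DT_y$ at $y\in\Sigma$, and that $\|\Psi-\id\|_{C^{1,\beta}}\le K\eta^\beta$.

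For $x\notin\Sigma$, the points $\Psi_a(x)$ with $\varphi_a(x)\ne0$ lie in a common ball in which the level sets of $C$ are convex. For a.e.\ $x$ they all lie in $\{C=\chi(x)\}$, and hence so does $\Psi(x)$. Since $\Sigma\subseteq\Gamma(\chi)$ has measure zero, $\chi=C\circ\Psi$ a.e. If $C=C_0$, then $0\in\Sigma$ and $T_0=\id$, which gives the last assertion.
\end{proof}

\section{Cusps, and proof of the main theorem}

\begin{lemma}\label{le:cusp}
Let $Y$ be minimizing in $\R^2$, and put $\chi(x)=Y(x_1/|x|^2,x_2/|x|^2)$ for $x\in\R^3\setminus\{0\}$. Then $\chi$ is almost minimal with $\alpha=1/3$ in a ball about $0$.
\end{lemma}
\begin{proof}
Constants here depend on $Y$. The partition $\chi$ is the image of the minimizing cylinder $Y(x_1,x_2)$ under the inversion $x\mapsto x/|x|^2$. By Lemma \ref{le:plane} its interfaces lie on finitely many spheres and planes, so $P(\chi,B_r(x))\le Kr^2$. Let $\{\chi'\ne\chi\}\Subset B_r(x)$, with $|x|$ and $r$ small. We may assume that $P(\chi',B_r(x))\le P(\chi,B_r(x))$.

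Suppose that $r\le|x|^{3/2}$. In $B_r(x)$ the partition $\chi$ minimizes the energy weighted by $|y|^{-4}$. This weight varies there by a factor of at most $1+Kr/|x|\le1+Kr^{1/3}$. So $P(\chi,B_r(x))\le P(\chi',B_r(x))+Kr^{7/3}$.

Suppose that $r>|x|^{3/2}$. Then $|y|^2\le h:=9r^{4/3}$ on $B_{2r}(x)$. Let $C$ be the cylinder over the blow-down limit of $Y$. It is a minimizing cone, and is invariant under the inversion. By Lemma \ref{le:plane}(2), the cylinder over $Y$ differs from $C$ only within a bounded distance of $\Gamma(C)$. So in $B_{2r}(x)$ the partition $\chi$ differs from $C$ only within distance $Kh$ of $\Gamma(C)$. We can therefore choose $s\in(r,2r)$ for which \eqref{eq:glue} holds and
\[
\HM^2(\{\chi\ne C\}\cap\partial B_s(x))\le Krh .
\]

A segment of $\Gamma(Y)$ gives a piece of a sphere or plane within distance $Kh$ of the $x_3$-axis. Its area in $B_s(x)$ is at most $Krh$. A half line of $\Gamma(Y)$ gives a set
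\[
\{y:\ \nu\cdot y=a|y|^2,\ t\cdot y\ge b|y|^2\},
\]
where $\{\nu\cdot y=0,\ t\cdot y\ge0\}$ is the corresponding face of $C$. In $B_s(x)$ this set is a graph over the plane $\nu^\perp$ with height at most $Kh$ and slope at most $Kh^{1/2}$, and its projection lies within $Kh$ of that face. Hence $P(\chi,B_s(x))\le P(C,B_s(x))+Krh$.

By \eqref{eq:glue} for $C$, we also have $P(C,B_s(x))\le P(\chi',B_s(x))+Krh$. As $rh=9r^{7/3}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(1) The blow-up limit $C$ at $x$ is unique by Lemma \ref{le:decay}, and it has the stated form by Theorem \ref{thm:epi}(1). For small $r$, Proposition \ref{pr:reg} applies to $\chi(x+r\,\cdot)$ and $C$, with $\eta$ as small as we like. The resulting map $\Psi$ is then a $C^{1,\beta}$ diffeomorphism near $0$. We take $\Phi(y)=x+r\Psi^{-1}(y/r)$.

(2) Let $Y$ be a minimizing partition of $\R^2$ that is not a cone about any point, and let $\chi$ be as in Lemma \ref{le:cusp}. By Lemma \ref{le:plane}(2), $Y$ has at least two junction points. So near $0$ the set $J(\chi)$ is a finite union of at least two distinct circles or lines, all tangent to the $x_3$-axis at $0$. Suppose that $\chi\circ\Phi$ agrees with a cone $C$ near $0$. Then $D\Phi(0)$ maps $J(C)$ onto the tangent cone of $J(\chi)$ at $0$, which is a line. So $J(C)$ is a line, and $J(\chi)$ is a single curve near $0$. This is a contradiction.
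\end{proof}

\section{Three fluids and other examples}\label{sec:three}

\begin{proposition}\label{pr:examples}
Condition \eqref{P} holds in each of the following cases:
\begin{enumerate}
\item[\emph{(a)}] $N\le3$;
\item[\emph{(b)}] $\sigma_+<\sqrt2\,\sigma_-$;
\item[\emph{(c)}] $\sigma_{ij}=|q_i-q_j|$ for points $q_i$ of a Euclidean space, no four of which are coplanar.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $Y$ is minimizing in $\R^2$ and has at least two junction points. As in Lemma \ref{le:fan}, there is a convex piecewise linear function whose gradient jumps by $\sigma_{ij}\nu$ across each interface. Its subdifferentials at the junction points are the polygons of the blow-up limits there. They form a face to face tiling of the polygon $Q$ of the blow-down limit. All these polygons satisfy \eqref{eq:diag}.

In case (a) they are congruent triangles, so there is room for only one tile.

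In case (b) they are triangles, since a convex polygon with four or more sides has an angle of at least $90^\circ$, and hence a diagonal of length at least $\sqrt2\,\sigma_-$. These triangles are acute. So each tile has area at least $\frac{\sqrt3}4\sigma_-^2$, while $Q$ has area less than $\frac{\sqrt3}2\sigma_-^2$. Again there is room for only one tile.

In case (c), send each vertex with label $i$ to $q_i$. Each of our polygons goes to a closed polygon with the same side lengths and, by \eqref{eq:diag}, angles at least as large. Its total curvature is then at most $2\pi$, so it is planar by Fenchel's theorem. Thus all our polygons are triangles. The map on vertices extends to a map on $Q$ that is isometric on each tile. It is $1$-Lipschitz and preserves the distances between the corners of $Q$, so it is an isometry. The tiling has at least four vertices, which gives four coplanar points $q_i$.

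In all cases we reach a contradiction, and Lemma \ref{le:plane}(2) gives \eqref{P}.
\end{proof}

By \cite{LM}, the fan of a $\sigma$-polytope is minimizing if every fluid occurs as the label of exactly one vertex and \eqref{eq:diag} holds. So by (c), every three dimensional convex polytope with no four coplanar vertices occurs in Theorem \ref{mainthm}(1) for suitable tensions. On the other hand, let $N=4$, $\sigma_{12}=\sigma_{23}=\sigma_{34}=\sigma_{41}=1$ and $\sigma_{13}=\sigma_{24}=3/2$. The fan of the unit square is then minimizing, and for all nearby tensions so is the fan of a nearby quadrilateral. By Lemma \ref{le:threerays}, condition \eqref{P} fails for these tensions.

\begin{proof}[Proof of Theorem \ref{thm:three}]
By Proposition \ref{pr:examples} and Theorem \ref{mainthm}, it is enough to show that the fan $C$ of a simplicial three dimensional $\sigma$-polytope $Q$ is not minimizing when $N=3$.

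The neighbours of a vertex of $Q$ carry the two other labels alternately, so every vertex has even degree. By Euler's formula some vertex $p_0$ has degree four. Let $p_1,\dots,p_4$ be its neighbours in cyclic order. Then $p_1$ and $p_3$ have the same label, and so do $p_2$ and $p_4$. Let $\Omega$ be the closed cone on which $p_0\cdot x$ is largest. We are going to shrink this region.

Let $\psi=1$ on $B_1$, $\psi=1-\log|x|/\log R$ on $B_R\setminus B_1$, and $\psi=0$ outside $B_R$. Put $g_{p_0}(x)=p_0\cdot x-\psi(x)$, and $g_p(x)=p\cdot x$ for the other vertices. Let $D_p$ be the set where $g_p$ is largest, and let $\chi_R$ give to $D_p$ the label of $p$. Then $\chi_R=C$ outside $\Omega\cap B_R$.

In the interior of $\Omega$, the second largest value of $p\cdot x$ is attained only at neighbours of $p_0$. So if $D_p$ and $D_{p'}$ share an interface $S_{pp'}$ of positive area, then either $pp'$ is an edge of $Q$, or $\{p,p'\}$ is $\{p_1,p_3\}$ or $\{p_2,p_4\}$. In the first case the tension is $|p-p'|$. In the second case it is $0$.

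Let $\xi=p$ on $D_p$. The total mass of $\operatorname{div}\xi$ on $B_{2R}$ is the same as for $\psi=0$, and so it equals $P(C,B_{2R})$. The normal to $S_{pp'}$ is parallel to $p-p'$ unless one of the two vertices is $p_0$. In that case it deviates from $p-p'$ by an angle of at most $K|\nabla\psi|$, and for large $R$ the interface lies on a Lipschitz graph. Hence, with $K$ depending on $Q$,
\begin{equation}\label{eq:log}
\sum_{\{p,p'\}}|p-p'|\,\HM^2(S_{pp'}\cap B_{2R})\le P(C,B_{2R})+\frac K{\log R}.
\end{equation}
It remains to find a saving on the left side that does not depend on $R$.

Let $\Omega_l\subseteq\Omega$ be the closed cone on which $p_l\cdot x$ is largest among the four neighbours. These four cones cover $\Omega$. Each facet of $\Omega$ lies in one of them, in cyclic order. By the topological argument of Lemma \ref{le:noholes}, applied to a cross section of $\Omega$, two opposite cones share a ray; say $\Omega_1$ and $\Omega_3$. This ray lies in the interior of $\Omega$, because no face of $Q$ contains $p_0$, $p_1$ and $p_3$.

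Take a small ball $B\subseteq B_1\cap\Omega$, centred on the ray, and so close to $0$ that it misses $D_{p_0}$. In $B$ the sets $D_p$ do not depend on $R$. If $S_{p_1p_3}$ or $S_{p_2p_4}$ has positive area in $B$, then $P(\chi_R,B_{2R})$ is smaller than the left side of \eqref{eq:log} by a fixed amount. Otherwise all four cones meet along the ray, and in $B$ the partition $\chi_R$ is a cylinder over a planar cone with four rays and two fluids. This is not minimizing, by Lemma \ref{le:plane}(1). So a modification in $B$ saves a fixed amount. In both cases, for large $R$ we obtain a competitor with less energy than $C$.
\end{proof}

\end{document}
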